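\documentclass[a4paper]{amsart}
\usepackage[plain]{fullpage}
\usepackage{amsmath,amssymb}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\RigH}{\mathbf{RigH}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Tube}{Tube}
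\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Homotopy purity in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analytic form of the Morel--Voevodsky purity theorem which needs no base field. Consider a regular formal scheme whose reduction $Z$ is smooth over a perfect field of characteristic $p$. The cohomology of the punctured tube around $Z$, with coefficients in an arbitrary motivic space over $Z$, depends only on the normal bundle. In particular, varieties with good reduction have the same unstable rigid analytic homotopy theory over $\mathbb{Q}_p$ and over $\mathbb{F}_p(\!(t)\!)$. Here annuli are identified with their circles, a relation which is automatic for spectra and unnecessary in sufficiently ramified situations. We use the Nisnevich topology and invert no prime. The proof is a deformation argument on sites of truncated valuation rings.
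\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background}
Over a field, $\AA^1$-localization preserves connective spectra \cite{Mor05}. This fails over general bases \cite{Ayo06}. Schmidt and Strunk \cite{SS} showed that at most one degree is lost over a Dedekind scheme with infinite residue fields. Their bound by the dimension has since been proved over all noetherian bases of finite dimension, and also unstably \cite{DHKY,Dru,BK}.

To get from such bounds to computations over a discrete valuation ring $\fo$, one has to know how the generic fibre is attached to the special fibre. In other words, one has to know the homotopy type of a punctured neighbourhood of the special fibre. For a smooth closed subvariety of a smooth variety over a field, the answer is the homotopy purity theorem \cite[Thm.~3.2.23]{MV99}: the neighbourhood may be replaced by the normal bundle. Its proof compares the two by \'etale maps. No such maps exist for $\Spec\mathbb{F}_p\subset\Spec\mathbb{Z}_p$, where the punctured neighbourhood has characteristic $0$ and the normal bundle has characteristic $p$.

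Purity in mixed characteristic has therefore been established for one stable theory at a time. For \'etale cohomology it is Gabber's theorem \cite{Fuj02}, which was reproved by tilting in \cite{CS24}. D\'eglise conjectured it for the motivic sphere spectrum \cite{Deg18}. This is known rationally \cite{DFJK} and, over discrete valuation rings, after inverting $\eta$ \cite{Ron}.

The punctured neighbourhood exists as a rigid analytic space, so the problem can also be posed in Ayoub's rigid analytic homotopy theory \cite{Ayo15}. Ayoub, Gallauer and Vezzani describe the cohomology of the unit object under the assumption of \'etale descent, and suggest that this assumption might be unnecessary \cite[Introduction]{AGV}. With rational coefficients, rigid motives of good reduction are motives over the residue field with a monodromy operator \cite{BGV}. Over $k(\!(t)\!)$ with $k$ of characteristic zero there are integral descriptions of the stable category \cite{Ayo15,Park}.

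\subsection*{Aim and results}
Our aim is to show that purity in mixed characteristic is a geometric statement, valid for all coefficients and before any stabilization.

Let $k$ be a perfect field of characteristic $p>0$. Let $\fX$ be a regular formal scheme, formally of finite type over $W(k)$, whose reduction $Z$ is smooth over $k$, and let $I$ be the ideal of $Z$. The generic fibre $\fX_\eta$ is the punctured tube around $Z$. Deformation to the normal cone gives closed immersions $\fX\to\fD\leftarrow\fN$, where $\fN$ is the normal bundle of $Z$ completed along its zero section.

A motivic space $\cY$ over $Z$ defines a presheaf $\xi\cY$ on formal models, by evaluation on the reduced special fibre. We localize it with respect to the rigid Nisnevich topology and the closed unit disc, and denote the result by $\Phi_\cY$. We call this the \emph{plain} setting. In the \emph{annular} setting we also identify each closed annulus with its two boundary circles and its middle circle. The two settings agree for spectra (Lemma~\ref{lem:annuli}). Our main result is the following (cf.\ Theorem~\ref{thm:purity}).

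\begin{introtheorem}\label{intro:purity}
For every motivic space $\cY$ over $Z$, the restriction maps
\[
\Phi_\cY(\fX_\eta)\longleftarrow\Phi_\cY(\fD_\eta)\longrightarrow\Phi_\cY(\fN_\eta)
\]
are equivalences in the annular setting. If $p\in I^5$, they are also equivalences in the plain setting.
\end{introtheorem}

No connectivity, cellularity or dualizability is assumed of $\cY$. For this reason the theorem compares whole homotopy theories (cf.\ Corollary~\ref{cor:categories}).

\begin{introtheorem}\label{intro:fields}
Let $K$ be a complete discretely valued field of characteristic zero with residue field $k$. In the annular setting, the full subcategories of the unstable rigid analytic homotopy categories of $K$ and of $k(\!(t)\!)$ spanned by the objects $\xi\cY$ are equivalent. The equivalence takes the generic fibre of a smooth formal scheme with special fibre $Y$ to the generic fibre of $Y\,\hat\otimes\,k[\![t]\!]$. If the absolute ramification index of $K$ is at least $5$, the same holds in the plain setting.
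\end{introtheorem}

Both results come from Theorem~\ref{thm:truncation}. It says that an $\AA^1$-invariant sheaf on a site of truncated valuation rings remains homotopy invariant when it is pulled back to analytic spaces, and that its value on a regular model can be read off from a fixed truncation of that model. The idea that truncations connect the two characteristics goes back to Krasner and Deligne \cite{Del84}. It underlies tilting, including Vezzani's equivalence for rational motives over perfectoid fields \cite{Vez19}. Our rings are noetherian and no perfectoid cover of $\fX$ is taken, which is why $p$ need not be inverted. The main outside input is the theorem of Gabber and Ramero on cotangent complexes of valuation rings \cite{GR03}. We use neither alterations nor resolution of singularities.

The same method transports every homotopy invariant sheaf on analytic spaces of characteristic $p$ to ramified mixed characteristic (Corollary~\ref{cor:untilt}). In Section~\ref{sec:stable} we return to Dedekind schemes. Applying Theorem~\ref{intro:purity} to spheres gives D\'eglise's conjecture for regular schemes of finite type over them, when the residue fields are perfect. If these fields are also infinite, it follows that the shift in \cite{SS} does not occur for the $\PP^1$-stable sphere.

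Two limits of the results should be stated. Our unstable theorems concern the analytic tube, and we compare it with the algebraic gluing functor $i^*j_*$ only after $\PP^1$-stabilization. We also do not know whether the annular relation can be dropped when $p\notin I^5$.

\section{Preliminaries}\label{sec:prelim}

\noindent
Throughout, $k$ is a perfect field of characteristic $p>0$ and $W=W(k)$. Until Section~\ref{sec:stable}, rings are $W$-algebras and homomorphisms are $W$-linear. Presheaves take values in the $\infty$-category of spaces, and sheaves are not assumed to be hypercomplete.

\subsection*{Sites of rings}
Each of our sites is the opposite of a category of rings with pushouts, with a topology generated by finite families. We write $h_A$ for the presheaf represented by $A$, and $F(X)=\Map(X,F)$ for presheaves $X$ and $F$. A \emph{point} is an ind-object over which all coverings split. We denote it by its colimit ring. By Deligne's theorem \cite[VI.9.0]{SGA4}, a sieve is covering if it contains all points, and statements about sheaves of sets can be checked at points.

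Let $\cO$ be the presheaf $A\mapsto A$. A presheaf is \emph{motivic} if it is a sheaf and inverts all projections $h_A\times\cO\to h_A$. A map inverted by all motivic presheaves is a \emph{motivic equivalence}. We use two formal facts. First, restriction to a slice site commutes with motivic localization. Second, a functor between sites which takes points to points is cocontinuous, so restriction along it preserves local equivalences.

\begin{lemma}\label{lem:convex}
Let $Y$ be a sheaf of sets and let $X\subset Y\times\cO^m$ be a subsheaf. Suppose that at every point $R$ the fibres of $X(R)\to Y(R)$ are non-empty and stable under the operations $(w_0,w_1)\mapsto(1-\lambda)w_0+\lambda w_1$, for $\lambda\in R$. Then $X\to Y$ is a motivic equivalence.
\end{lemma}
\begin{proof}
The sheaf $Y$ is the colimit of the \v{C}ech nerve $X_\bullet$ of $X\to Y$. Hence $X\to Y$ is the colimit of the projections $X\times_YX_j\to X_j$. Each of these has a section, and the given operations define a homotopy which contracts it onto that section.
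\end{proof}

\subsection*{The rigid site}
An \emph{adic algebra} is a topological $W$-algebra $A$ which is complete for the $\varpi$-adic topology of some non-zero-divisor $\varpi$, such that $A/\varpi$ is of finite type over $W$ and $p$ is topologically nilpotent. These rings are noetherian and excellent \cite{KS21}. With adic homomorphisms they form a category $\cA$, whose pushouts are completed tensor products modulo torsion. We put $A_\sigma=\Spec(A/\varpi)_\red$. The presheaf $h_A\times\cO$ is represented by $A\langle x\rangle$.

A \emph{rational condition} $U$ on $A$ is a finite list of divisibility conditions $g_l\mid f_l$ which imply, in any $A$-algebra, that every $g_l$ divides a fixed power of $\varpi$. The corresponding sieve is represented by
\[
A_U=\bigl(A\langle y_l\rangle/(g_ly_l-f_l)\bigr)/(\varpi\text{-power torsion}).
\]
If $f_1,\dots,f_m$ generate an open ideal, the conditions $U_i=(f_i\mid f_j\text{ for all }j)$ form a \emph{standard covering}. We give $\cA$ the topology generated by the standard coverings and by the affine Nisnevich coverings of $\Spf A$. This is the Nisnevich topology of rigid geometry, expressed through formal models; see \cite[\S1.4]{AGV}.

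Descent for a standard covering is a finite limit condition. So is Nisnevich descent, in its formulation by excision \cite{MV99,AHW}. Hence filtered colimits of sheaves on $\cA$ are sheaves.

Let $A_\infty$ be a point of $\cA$. It is a henselian local ring in which $\varpi$ is a non-zero-divisor and a non-unit. By the standard coverings, every element outside $\mathfrak{p}=\bigcap_m\varpi^mA_\infty$ divides a power of $\varpi$, and of two such elements one divides the other. Thus $A_\infty/\mathfrak{p}$ is a valuation ring. The ring $A_\infty[1/\varpi]$ is local with maximal ideal $\mathfrak{p}$, and it is henselian because the pair $(A_\infty,\mathfrak{p})$ is.

Formal schemes are assumed to be separated, quasi-compact and formally of finite type over $W$. The presheaf $\fX_\eta$ sends $A$ to the set of adic morphisms $\Spf A\to\fX$. Blowing up an ideal of definition does not change the associated sheaf. We write $\RigH(\fX)$ for the category of motivic presheaves on adic algebras over $\fX$. For $\fX=\Spf\fo$, with $\fo$ a complete discrete valuation ring, the usual category built from smooth rigid varieties is a full subcategory of it.

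\subsection*{Coefficients}
Let $Z$ be a smooth $k$-scheme and let $\HH(Z)$ be its Morel--Voevodsky category. An adic algebra \emph{over} $Z$ is one equipped with a $k$-morphism $A_\sigma\to Z$. For $Y$ smooth over $Z$ put $(\xi Y)(A)=\Hom_Z(A_\sigma,Y)$, and extend $\xi$ to presheaves by colimits. This functor preserves motivic equivalences. For $\fX$ with a morphism $\fX_\red\to Z$, it induces $\xi\colon\HH(Z)\to\RigH(\fX)$. The following standard lemma identifies $\xi$ with the generic fibre functor; compare \cite{Ayo15,AGV}.

\begin{lemma}\label{lem:xi}
Let $\fY\to\fX$ be smooth and adic, with reduction $Y\to Z$. Then $\fY_\eta\to\xi Y$ is a motivic equivalence over $\fX$.
\end{lemma}
\begin{proof}
By Zariski descent we may assume that $\fX$ and $\fY$ are affine. Write $A_\sigma=\Spec\bar A$, and let $\Delta^\bullet$ denote the algebraic simplices. The homomorphism
\[
A\langle\Delta^n\rangle\longrightarrow A\langle\partial\Delta^n\rangle\times_{\bar A[\partial\Delta^n]}\bar A[\Delta^n]
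\]
is surjective with topologically nilpotent kernel. By smoothness, $\fY(A\langle\Delta^\bullet\rangle)\to Y(\bar A[\Delta^\bullet])$ is therefore a trivial Kan fibration. So the map in question induces an equivalence of singular constructions.
\end{proof}

Let $\rho(A)=\Spec A[1/\varpi]$. We regard $\rho$ as a functor to a sufficiently large Nisnevich site of noetherian schemes of finite dimension.

\begin{lemma}\label{lem:rho}
The restriction functor $\rho^*$ takes $\AA^1$-Nisnevich equivalences to motivic equivalences.
\end{lemma}
\begin{proof}
The functor $\rho$ takes points to henselian local schemes, so $\rho^*$ preserves local equivalences. It also preserves colimits and products, and $\rho^*\AA^1$ is an $\cO$-module, hence contractible.
\end{proof}

\subsection*{Annuli}
Write $f\sim g$ if $f\mid g$ and $g\mid f$. For $b\in A$ dividing a power of $\varpi$, consider the rational conditions
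\begin{equation}\label{eq:annuli}
\sA(b)=(x\mid b),\qquad \sC_0=(x\sim1),\qquad \sC_{1/2}(b)=(x^2\sim b),\qquad \sC_1(b)=(x\sim b)
\end{equation}
on $A\langle x\rangle$. They define an annulus and three circles in it.

\begin{defi}
A motivic presheaf is \emph{annular} if it inverts the inclusions of these three circles into $\sA(b)$, for all $A$ and $b$. In the \emph{annular setting}, $L$ denotes localization onto the annular presheaves and $\RigH(\fX)$ consists of these. In the \emph{plain setting}, $L$ is motivic localization. In both settings we put $\Phi_\cY=L\xi\cY$.
\end{defi}

Part (1) of the next lemma is the usual computation of the motive of an annulus, which goes back to \cite{Ayo15}.

\begin{lemma}\label{lem:annuli}
\begin{enumerate}
\item Every motivic presheaf of spectra is annular.
\item Let $F$ be annular and put $A_1=A\langle y,v^{\pm1}\rangle/(y^2v-b)$. Then, naturally in the pair $(A,b)$,
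\[
F(A)\simeq\Tot\bigl([j]\mapsto F(A_1\langle u_1^{\pm1},\dots,u_j^{\pm1}\rangle)\bigr).
\]
\item On a site of adic algebras with a chosen generator $t$ of an ideal of definition, it suffices to test annularity for $b$ dividing $t^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $e=1,2$, the unit disc is covered by $(b\mid x^e)$ and $(x^e\mid b)$, which meet in $(x^e\sim b)$. The unit disc and $(b\mid x^e)$ are both contracted by $x\mapsto\lambda x$. By stability, a motivic presheaf of spectra inverts $(x^e\sim b)\to(x^e\mid b)$. For $e=1$ this treats $\sC_1(b)$, and the involution $x\mapsto b/x$ of $\sA(b)$ then treats $\sC_0$. Finally, $\sA(b)$ is the union of $(x^2\mid b)$ and its image under the involution, and these meet in $\sC_{1/2}(b)$. So the case $e=2$ treats $\sC_{1/2}(b)$.

(2) The algebra $A_1$ represents $\sC_{1/2}(b)$. The group $\cO^\times$ acts on $\sC_0\to\sA(b)\leftarrow\sC_{1/2}(b)$ by multiplication, and $F$ inverts the induced maps of bar constructions in every degree. The bar construction of $\sC_0=h_A\times\cO^\times$ has colimit $h_A$.

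(3) The condition is local on $A$, so we may assume $b=t^{2j}b'$ with $b'\mid t^2$. Consider the sequence
\[
1,\ t,\ \dots,\ t^j,\ t^jb',\ t^{j+1}b',\ \dots,\ b.
\]
For consecutive terms $c,c'$, the sieve $(c\mid x,\ x\mid c')$ is isomorphic to $\sA(t)$ or to $\sA(b')$. These sieves cover $\sA(b)$, and each meets the union of its predecessors in one of its boundary circles. The middle circle of the piece $\sA(b')$ is $\sC_{1/2}(b)$. The claim follows by repeated use of Mayer--Vietoris squares.
\end{proof}

\section{Sheaves on truncated valuation rings}\label{sec:truncation}

\noindent
Put
\[
\delta=p-t^2a\in W[t,a],\qquad\Lambda=W[t,a]/(\delta),\qquad\Lambda_n=\Lambda/t^n.
\]
Let $\cA_\Lambda$ be the site of adic algebras with a $\Lambda$-algebra structure for which $t$ generates an ideal of definition. It is a slice of $\cA$. We call $A\in\cA_\Lambda$ \emph{presented} if for every $n$ there are a smooth $W$-algebra $P$, elements $t,a\in P$ and an isomorphism of $\Lambda$-algebras
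\[
A/t^n\cong P/(p-t^2a,\,t^n).
\]

For $n\geq3$ let $\cD_n$ be the category of finitely generated $\Lambda_n$-algebras. A \emph{test ring} is a valuation ring $V$ over $\Lambda$ in which $t$ is neither zero nor a unit, and for which $V/t$ is henselian. We declare a sieve on $B\in\cD_3$ to be covering if every homomorphism $B\to V/t^3$, with $V$ a test ring, factors through one of its members. A motivic presheaf on $\cD_n$ is called annular if it inverts the inclusions of the sieves \eqref{eq:annuli} on $B[x]$, for all $B\in\cD_n$ and all $b\in B$ dividing $t^2$. The topology for $n>3$ is defined below.

\begin{theorem}\label{thm:truncation}
Let $F$ be a motivic presheaf on $\cD_3$, and let $F^\an$ be the sheaf on $\cA_\Lambda$ associated with $A\mapsto F(A/t^3)$.
\begin{enumerate}
\item The sheaf $F^\an$ is motivic. It is annular if $F$ is.
\item If $A$ is presented, then $F(A/t^3)\to F^\an(A)$ is an equivalence.
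\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:relative}
The theorem holds with the same proof if all rings are equipped with a morphism from their reduced special fibre to a fixed $k$-scheme $Z$. Indeed, every construction below takes place over a given object and inherits such a morphism from it. We omit $Z$ from the notation.
\end{remark}

\subsection*{Outline of the proof}
We pass from precision $t^n$ to precision $t^{n+1}$, one step at a time. To an algebra $B\in\cD_{n+1}$ we attach the locus $\Lift(B)$ of those points of $B/t^n$ which can be lifted to points of $B$. The ring in which the point takes its values is lifted too, and so are the elements $t$ and $a$. Changing the lift of $a$ amounts to varying $p$ as if it were a coordinate. This takes the place of the base field.

The theorem of Gabber and Ramero shows that these deformations are governed by linear algebra (Lemmas~\ref{lem:cotangent} and~\ref{lem:linear}). As a result, $\Lift$ preserves \v{C}ech nerves of coverings up to maps with convex fibres (Lemma~\ref{lem:lift}). An $\AA^1$-invariant sheaf inverts such maps, so $B\mapsto F(\Lift(B))$ is again a sheaf. This gives the induction step (Proposition~\ref{prop:step}), and we conclude by letting $n$ grow.

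\subsection*{The truncated sites}
Every covering sieve on $B\in\cD_3$ contains a finite covering family. Otherwise, choose for each finite subfamily a homomorphism $B\to V/t^3$ which factors through none of its members. A suitable ultraproduct of these would factor through no member of the sieve, although ultraproducts of test rings are test rings.

Let $r\colon\cD_{n+1}\to\cD_n$ be reduction modulo $t^n$. For a sieve $U$ on $B/t^n$, let $r^{-1}U$ be the sieve of those $B\to B'$ whose reduction lies in $U$. Inductively, we give $\cD_{n+1}$ the topology generated by
\begin{enumerate}
\item[(A)] the sieves $r^{-1}U$, for $U$ a finitely generated covering sieve on $B/t^n$;
\item[(B)] the sieves $(t\mid x)$, for $x\in B$ with $t^nx=0$.
\end{enumerate}
Both classes are stable under pullback. For $C=(B/t^n)[y]/(g)$, where $y$ is a tuple of variables and $g$ a tuple in $B[y]$, put
\[
B_C=B[y,w]/(g-t^nw).
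\]
If $U$ is generated by algebras $C_i$, then $r^{-1}U$ is generated by the $B_{C_i}$. So the topology is generated by finite families.

We call a point of $\cD_n$ an \emph{$n$-point}. By construction, a $\Lambda_{n+1}$-algebra $R$ is an $(n+1)$-point if and only if $R/t^n$ is an $n$-point and $\Ann_R(t^n)=tR$. In particular, $V/t^n$ is an $n$-point for every test ring $V$.

\begin{lemma}\label{lem:points}
An $n$-point $R$ is a henselian local ring, of any two elements of $R$ one divides the other, and $\Ann_R(t^i)=t^{n-i}R$ for $0\leq i\leq n$.
\end{lemma}
\begin{proof}
For $n=3$, these properties say that certain sieves contain $R$. Those sieves are covering because the rings $V/t^3$ have the properties.

Let $n>3$. The first property depends only on $R/t$, and the third follows from its case $i=n-1$. For $x\in R$ we have $t\mid x$ or $x\mid t$, since this holds modulo $t^3$. So each element is $0$ or of the form $t^ix'$ with $x'\mid t$. Two divisors of $t$ are comparable modulo $t^3$, hence comparable. This gives the second property.
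\end{proof}

\subsection*{The cotangent complex}
Tensor products with cotangent complexes are derived. The elements $\delta,t^n$ form a regular sequence in $W[t,a]$, and their differentials are divisible by $t$. Thus $H_1(\LL_{\Lambda_n/W}\otimes M)=M\delta\oplus Mt^n$ for every $\Lambda_1$-module $M$.

\begin{lemma}\label{lem:cotangent}
Let $R$ be an $n$-point and let $M$ be an $R/t$-module. Then $M\delta\oplus Mt^n\to H_1(\LL_{R/W}\otimes M)$ is an isomorphism.
\end{lemma}
\begin{proof}
By the transitivity sequence, it suffices to prove the following for all $M$:
\begin{equation}\label{eq:star}
H_2(\LL_{R/\Lambda_n}\otimes M)=0,\qquad H_1(\LL_{R/\Lambda_n}\otimes M)\to M\,dt\oplus M\,da\ \text{ is injective.}
\end{equation}

First let $R=V/t^n$ for a test ring $V$. Since $V$ is $t$-torsion-free, we may replace $\LL_{R/\Lambda_n}$ by $\LL_{V/\Lambda}$. By transitivity for $W\to\Lambda\to V$, it is then enough to show
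\begin{equation}\label{eq:V}
H_2(\LL_{V/W}\otimes M)=0,\qquad M\delta\xrightarrow{\ \sim\ }H_1(\LL_{V/W}\otimes M).
\end{equation}
Let $V'$ be an extension of $V$ to an algebraic closure of its fraction field. It is faithfully flat over $V$, so we may assume that $M$ is a $V'/t$-module. By \cite[Thm.~6.5.8]{GR03}, the cotangent complex of any extension of valuation rings has no homology in degrees above $1$, and its $H_1$ is torsion-free. Modules over a valuation ring have flat dimension at most $1$, so $H_i(\LL_{V'/V}\otimes M)=0$ for $i\geq2$. Hence $H_i(\LL_{V/W}\otimes M)\to H_i(\LL_{V'/W}\otimes M)$ is injective for $i\geq1$, and it suffices to prove \eqref{eq:V} for $V'$.

As $pM=0$, we may replace $V'$ by its $p$-adic completion. This is a perfectoid ring, and it is perfect if $p=0$. So it equals $A_{\inf}/(d)$, where $A_{\inf}$ is the ring of Witt vectors of a perfect local $k$-algebra and $d$ is a non-zero-divisor \cite[\S3]{BMS}. Since $\LL_{A_{\inf}/W}\otimes M=0$, the complex $\LL_{V'/W}\otimes M$ is $Md$, placed in degree $1$. Lift $t,a$ to $\tilde t,\tilde a\in A_{\inf}$ and write $p-\tilde t^{\,2}\tilde a=cd$. Let $\kappa$ be the residue field of $A_{\inf}$. In $W(\kappa)$ the left side has valuation exactly $1$, and $d$ is a non-unit. So $c$ is a unit, which proves \eqref{eq:V}.

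Next let $R$ be any $3$-point. The group $H_2$ and the kernel in \eqref{eq:star} are functors of the pair $(R,M)$ which commute with filtered colimits. An element of either therefore comes from a pair $(B,M_0)$ with $B\in\cD_3$. Consider the sieve of those $B\to B'$ for which it vanishes in the group attached to $(B',M_0\otimes_BB')$. By the first case this sieve is covering. So $B\to R$ factors through it, and the element is zero.

Finally, for $n>3$ we have $R\otimes^{\mathrm L}_{\Lambda_n}\Lambda_3=R/t^3$ by Lemma~\ref{lem:points}. So \eqref{eq:star} for $R$ is the same statement as \eqref{eq:star} for $R/t^3$.
\end{proof}

\subsection*{Liftable points}
Let $R$ be a $\Lambda_n$-algebra and put $R_1=R/t$. Let $P_R$ be the polynomial $W$-algebra on symbols $[x]$, for $x\in R$, and let $J$ be the kernel of $P_R\to R$. Define
\[
E(R)=P_R\big/\bigl(J^2+[t]J+(p-[t]^2[a])\bigr),\qquad Q=\ker(E(R)\to R).
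\]
The functor $E$ commutes with filtered colimits. The ideal $Q$ has square zero and is an $R_1$-module. Consequently, for \emph{all} lifts $t',a'\in E(R)$ of $t,a$ we have
\begin{equation}\label{eq:anylift}
p=t'^{\,2}a',\qquad t'^{\,n}=[t]^n,\qquad t'^{\,n+1}=0.
\end{equation}
We write $t^n$ for the element $[t]^n$ of $Q$.

\begin{lemma}\label{lem:linear}
Let $R$ be an $n$-point.
\begin{enumerate}
\item The map $R_1\to Q$, $\beta\mapsto\beta t^n$, is universally injective.
\item Let $x\in E(R)^m$ and let $f$ be a tuple of polynomials over $W$ such that $f(x)$ has entries in $Q$. Let $Df$ be the Jacobian matrix at $x$, viewed over $R_1$. Then
\[
f(x)=Df\cdot z+\beta t^n
\]
for some $z\in Q^m$ and some tuple $\beta$ in $R_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For an $R_1$-module $M$, the group $H_1(\LL_{R/W}\otimes M)$ is the kernel of $d\colon J/J^2\otimes M\to\Omega_{P_R/W}\otimes M$. By Lemma~\ref{lem:cotangent}, the sequence of ordinary tensor products
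\[
0\to M\xrightarrow{\ t^n\ }Q\otimes M\xrightarrow{\ d\ }\Omega_{P_R/W}\otimes M
\]
is exact. This proves (1), and shows that $Q/R_1t^n\to\Omega_{P_R/W}\otimes R_1$ is universally injective. Recall that a finite linear system with constants in a universally injective submodule is solvable there if it is solvable in the ambient module \cite[Tag 058K]{Stacks}. The system $Df\cdot z=d(f(x))$ is solved by the differentials of lifts of the $x_j$ to $P_R$. This gives (2).
\end{proof}

\begin{defi}
For $B\in\cD_{n+1}$, let $\Lift(B)\subset h_{B/t^n}$ be the sieve of those $B/t^n\to R$ for which $B\to R$ lifts to a homomorphism of $W$-algebras $B\to E(R)$.
\end{defi}

This is functorial in $B$. Since $B$ is finitely presented over $W$, the stalk of $\Lift(B)$ at an $n$-point $R$ has the same description.

\begin{lemma}\label{lem:lift}
Let $B\in\cD_{n+1}$.
\begin{enumerate}
\item We have $\Lift(B[x])=\Lift(B)\times\cO$. If $B=P/(p-t^2a,t^{n+1})$ with $P$ smooth over $W$, then $\Lift(B)=h_{B/t^n}$.
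\item If $x\in B$ and $t^nx=0$, then $t\mid x$ at every point of $\Lift(B)$.
\item If $R'$ is an $(n+1)$-point, then the reduction of any homomorphism $B\to R'$ lies in $\Lift(B)$.
\item For $C=(B/t^n)[y]/(g)$, the map $\Lift(B_C)\to\Lift(B)\times_{h_{B/t^n}}h_C$ is a motivic equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first claim is clear. For the second, lift $P\to R$ to $E(R)$ by smoothness. The two relations then hold by \eqref{eq:anylift}.

(2) A lift $B\to E(R)$ gives $xt^n=0$ in $Q$. By Lemma~\ref{lem:linear}(1), $x$ vanishes in $R_1$.

For the remaining parts write $B=W[X]/(f)$.

(3) Put $R=R'/t^n$. Choosing lifts of the elements of $R$ gives a homomorphism $E(R)\to R'$ over $R$. On kernels it induces an $R_1$-linear map $\ell\colon Q\to t^nR'\cong R_1$ with $\ell(t^n)=1$. In particular, it is surjective. Choose $x$ in $E(R)$ lifting the image of $X$ in $R'$. Then $f(x)$ has entries in $\ker\ell$. Write $f(x)=Df\cdot z+\beta t^n$ by Lemma~\ref{lem:linear}(2). Applying $\ell$ gives $\beta=-Df\cdot\ell(z)$. Hence $f(x-z+\ell(z)t^n)=0$, and this defines the required lift.

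(4) We have $h_{B_C/t^n}=h_C\times\cO^m$, with coordinates $w$ on the second factor. We check the hypotheses of Lemma~\ref{lem:convex} at an $n$-point $R$.

Take a point of the target. Choose $x$ in $E(R)$ defining a lift of $B\to R$, and choose any lift of the values of $y$. Lemma~\ref{lem:linear}(2), applied to the combined system $(f,g)$ in the variables $(X,y)$, gives
\[
0=f(x)=Df\cdot z+\beta t^n,\qquad g(x,y)=Dg\cdot z+\beta't^n.
\]
By Lemma~\ref{lem:linear}(1), the first equation implies $\beta=Df\cdot c$ for a tuple $c$ in $R_1$. Subtract $z+ct^n$ from $(x,y)$. At the new values, $f$ still vanishes and $g$ is divisible by $t^n$. This defines $B_C\to E(R)$, so the fibre is non-empty.

Now let $\varphi_0,\varphi_1\colon B_C\to E(R)$ lift two points of the same fibre, and let $\lambda\in E(R)$. On $B[y]$ the difference $\varphi_1-\varphi_0$ is a derivation with values in $Q$. So $\varphi=(1-\lambda)\varphi_0+\lambda\varphi_1$ is a homomorphism on $B[y]$, and
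\[
\varphi(g)=t^n\bigl((1-\lambda)\varphi_0(w)+\lambda\varphi_1(w)\bigr).
\]
By \eqref{eq:anylift}, $\varphi$ extends to $B_C$ with $w\mapsto(1-\lambda)\varphi_0(w)+\lambda\varphi_1(w)$. So the fibre is stable under the required operations.
\end{proof}

\subsection*{Increasing the precision}

\begin{proposition}\label{prop:step}
Let $F$ be a motivic presheaf on $\cD_n$ and let $F'$ be the sheafification of $r^*F$ on $\cD_{n+1}$. Then $F'$ is motivic, and it is annular if $F$ is. If $\Lift(B)=h_{B/t^n}$, then $F(B/t^n)\to F'(B)$ is an equivalence.
\end{proposition}
\begin{proof}
Define a presheaf on $\cD_{n+1}$ by $G(B)=F(\Lift(B))$. We claim that for every finitely generated sieve $U$ on $B/t^n$ the natural map
\begin{equation}\label{eq:sieve}
F(\Lift(B)\cap U)\longrightarrow G(r^{-1}U)
\end{equation}
is an equivalence. Choose generators $C_i$ of $U$. The sieve $r^{-1}U$ is the colimit of the \v{C}ech nerve of the $B_{C_i}$. The terms of this nerve are the algebras $B_C$ for $C=C_{i_0}\otimes\dots\otimes C_{i_j}$, with the product presentation. By Lemma~\ref{lem:lift}(4), the value of $G$ on such a term is $F(\Lift(B)\times_{h_{B/t^n}}h_C)$. These fibre products form a \v{C}ech nerve with colimit $\Lift(B)\cap U$, which proves the claim.

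For a sieve of type (A), the inclusion $\Lift(B)\cap U\to\Lift(B)$ is a local isomorphism. A sieve of type (B) equals $r^{-1}U$ for $U=(t\mid x)$, and the same holds by Lemma~\ref{lem:lift}(2). So $G$ is a sheaf by \eqref{eq:sieve}. It is motivic by Lemma~\ref{lem:lift}(1).

Let $b\mid t^2$. As $n\geq3$, an element congruent to $b$ modulo $t^n$ is a unit multiple of $b$, and $b\mid t^n$. Hence each of the sieves \eqref{eq:annuli} on $B[x]$ is $r^{-1}$ of the corresponding sieve on $B[x]/t^n$. If $F$ is annular, it inverts the base change of the annular inclusions to any presheaf over $h_{B/t^n}$, in particular to $\Lift(B)$. Then \eqref{eq:sieve} shows that $G$ is annular.

Since $G$ is a sheaf, the restriction map $r^*F\to G$ factors through a map $\varepsilon\colon F'\to G$. On the other hand, $r^{-1}\Lift(B)$ is a covering sieve on $B$ by Lemma~\ref{lem:lift}(3). This gives a map, natural in $B$,
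\[
\gamma\colon G(B)\longrightarrow\Map(r^*\Lift(B),r^*F)\longrightarrow F'(r^{-1}\Lift(B))\simeq F'(B).
\]
Its composite with $r^*F\to G$ is the sheafification map. Therefore $\gamma\varepsilon\simeq\mathrm{id}$, and $F'$ is a retract of $G$. This proves the first assertion.

If $\Lift(B)=h_{B/t^n}$, the composite $F(B/t^n)\to F'(B)\to G(B)$ is an equivalence. Then $\varepsilon$ has both a left and a right inverse at $B$, and the second assertion follows.
\end{proof}

\subsection*{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:truncation}]
Put $F_3=F$ and $F_{n+1}=F_n'$. For $A\in\cA_\Lambda$ define
\[
F_\infty(A)=\colim_nF_n(A/t^n).
\]
If $A_\infty$ is a point of $\cA_\Lambda$, then $A_\infty/\bigcap_mt^mA_\infty$ is a test ring. So each functor $A\mapsto A/t^n$ takes points to points, and the transition maps in the colimit are local equivalences of presheaves on $\cA_\Lambda$. By Proposition~\ref{prop:step} and Lemma~\ref{lem:lift}(1), the presheaf $F_\infty$ is $\cO$-invariant and $F(A/t^3)\simeq F_\infty(A)$ for presented $A$. It remains to show that $F_\infty$ is a sheaf, so that $F_\infty=F^\an$, and that it is annular if $F$ is.

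By Lemma~\ref{lem:points}, each presheaf $A\mapsto F_n(A/t^n)$ satisfies Nisnevich descent. Hence so does $F_\infty$.

Let $U=(g_l\mid f_l)_l$ be a rational condition on $A$, and let $U_n$ be the sieve on $A/t^n$ defined by the same condition. We claim that the maps $h_{A_U/t^n}\to U_n$ induce an equivalence
\begin{equation}\label{eq:rational}
\colim_nF_n(U_n)\xrightarrow{\ \sim\ }F_\infty(A_U).
\end{equation}
Choose $e$ such that the condition implies $g_l\mid t^e$ and such that $t^e$ kills the torsion of $\tilde A=A\langle y_l\rangle/(g_ly_l-f_l)$. Let $m=n+e$, and let $R$ be an $m$-point of $U_m$. A choice of solutions $y_l$ defines $\tilde A\to R$. Since $\Ann_R(t^e)=t^nR$, the composite $\tilde A\to R/t^n$ is independent of the choice and factors through $A_U$. We thus obtain a map from $U_m$ to the sheafification of $R\mapsto\Hom(A_U/t^n,R/t^n)$. It induces the middle map in
\[
F_n(U_n)\to F_n(A_U/t^n)\to F_m(U_m)\to F_m(A_U/t^m).
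\]
Both composites of two consecutive maps are the transition maps. This proves \eqref{eq:rational}.

By Lemma~\ref{lem:points}, the sieves attached to a standard covering of $A$ cover $A/t^n$. Their intersections come from rational conditions as well. Since descent for such a covering is a finite limit condition, \eqref{eq:rational} shows that $F_\infty$ satisfies it. So $F_\infty$ is a sheaf. If $F$ is annular, then \eqref{eq:rational} gives the annular condition for $b\mid t^2$, which suffices by Lemma~\ref{lem:annuli}(3).
\end{proof}

\begin{corollary}\label{cor:localization}
Let $H$ be any presheaf on $\cD_3$ and let $\Phi$ be the localization of $A\mapsto H(A/t^3)$ on $\cA_\Lambda$, in the plain or the annular setting. Then $\Phi(A)\simeq(LH)(A/t^3)$, naturally in the presented algebra $A$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:truncation}, it suffices to show that restriction along $A\mapsto A/t^3$ preserves $L$-equivalences. It preserves limits, colimits and local equivalences, and it takes $\cO$ to the contractible presheaf $\cO/t^3$.

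For an annular inclusion we may work over a representable presheaf $h_A$. A divisor of $t^2$ in $A/t^3$ lifts to a divisor $b$ of $t^2$ in $A$. Each sieve \eqref{eq:annuli} for $b$ maps onto the restriction of the corresponding truncated sieve, and the fibres are cosets of $t^3\cO$. By Lemma~\ref{lem:convex}, the restricted inclusion is motivically equivalent to an annular inclusion.
\end{proof}

\section{Homotopy purity}\label{sec:purity}

\noindent
Let $\fX$ be a regular formal scheme whose reduction $Z$ is smooth over $k$, and let $I$ be the ideal of $Z$. For $\fX=\Spf R$, let $\fD$ be the formal spectrum of the completion of $R[s,Is^{-1}]$ along the ideal generated by $Is^{-1}$. In general we define $\fD$ by gluing. It is regular, with reduction $Z\times\AA^1$. Its fibres at $s=1$ and $s=0$ are $\fX$ and the completed normal bundle $\fN$.

\begin{theorem}\label{thm:purity}
Work in the annular setting, or work in the plain setting and assume $p\in I^5$. Then for every $\cY\in\HH(Z)$ the maps $\Phi_\cY(\fX_\eta)\leftarrow\Phi_\cY(\fD_\eta)\to\Phi_\cY(\fN_\eta)$ are equivalences.
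\end{theorem}

\subsection*{Regular families}

\begin{defi}
A \emph{regular family} over $Z$ consists of an adic algebra $A$ over $Z$, a generator $\pi$ of an ideal of definition and an element $s\in A$, subject to the following condition: $A/\pi$ is a polynomial ring $C[s]$ over a smooth $k$-algebra $C$, and $A_\sigma\to Z$ factors through $\Spec C$. A motivic presheaf $F$ is \emph{pure} if $F(A)\to F(A/s)$ is an equivalence for every regular family.
\end{defi}

\begin{lemma}\label{lem:global}
A pure presheaf inverts $\fX_\eta\to\fD_\eta\leftarrow\fN_\eta$. If $p\in I^5$, only regular families with $p\in\pi^5A$ are needed for this conclusion.
\end{lemma}
\begin{proof}
Blow up the reductions of the three formal schemes. This does not change their generic fibres. The blow-up of $\fD$ has exceptional divisor $E\times\AA^1$, where $E$ is the projectivized normal bundle of $Z$. Its fibres at $s=1$ and $s=0$ are the other two blow-ups. By Zariski descent we may restrict to an affine open subset $\Spec C$ of $E$ on which $\cO(1)$ is trivial. Over it, the blow-up of $\fD$ is $\Spf A$, where $(A,\pi,s)$ and $(A,\pi,s-1)$ are regular families and $IA\subset\pi A$.
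\end{proof}

Theorem~\ref{thm:purity} follows from this lemma and the next proposition.

\begin{proposition}\label{prop:pure}
In the annular setting, $\Phi_\cY$ is pure. In the plain setting, $\Phi_\cY(A)\to\Phi_\cY(A/s)$ is an equivalence for all regular families with $p\in\pi^5A$.
\end{proposition}
\begin{proof}
Suppose first that $p\in\pi^5A$, in either setting. Make $A$ and $A/s$ into objects of $\cA_\Lambda$ by $t=\pi$ and $a=p/\pi^2$.

The algebra $A$ is presented. To see this, choose a smooth $W$-algebra $P_0$ lifting $A/t$ \cite[Tag 07M8]{Stacks}, and lift $P_0\to A/t$ to $A$. Then $P=P_0[t]\to A/t^n$ is surjective, so we may lift $a$ to $P$. The induced surjection $P/(p-t^2a,t^n)\to A/t^n$ is an isomorphism modulo $t$. Since $t$ is a non-zero-divisor in $A$, it is an isomorphism on all $t$-adic graded pieces, hence an isomorphism. The same argument applies to $A/s$.

By its definition, $\xi\cY$ has the form $A\mapsto H(A/t^3)$ for a presheaf $H$ on $\cD_3$ over $Z$. By Corollary~\ref{cor:localization} and Remark~\ref{rem:relative}, the map in question is
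\[
(LH)(A/t^3)\longrightarrow(LH)(A/(t^3,s)).
\]
Now $a\in t^3A$. So $A/t^3$ is a flat algebra over $\Lambda_3/a=k[t]/t^3$ with smooth reduction $C[s]$. Lifting $C$ gives an isomorphism $A/t^3\cong(C[t]/t^3)[s]$ over $Z$. The map is therefore an equivalence, by the $\cO$-invariance of $LH$.

In the annular setting we reduce to this case. Every regular family has $p\in\pi A$. Suppose $p\in\pi^eA$ and apply Lemma~\ref{lem:annuli}(2), with $b=\pi$, to $A$ and to $A/s$. Each term
\[
A\langle y,v^{\pm1},u_1^{\pm1},\dots,u_j^{\pm1}\rangle/(y^2v-\pi)
\]
is a regular family with respect to $y$ and $s$, since its quotient by $y$ is $C[v^{\pm1},u_1^{\pm1},\dots,u_j^{\pm1}][s]$. In it, $y^{2e}$ divides $p$. So the assertion for the exponent $2e$ implies the assertion for $e$. Three such steps lead from the exponent $8$, which is already treated, to the exponent $1$.
\end{proof}

\subsection*{Comparing the two characteristics}
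The case $\fX=\Spf\fo$, $\fN=\Spf k[\![t]\!]$ of the following corollary is Theorem~\ref{intro:fields}.

\begin{corollary}\label{cor:categories}
Under the hypotheses of Theorem~\ref{thm:purity}, the restriction functors
\[
\RigH(\fX)\longleftarrow\RigH(\fD)\longrightarrow\RigH(\fN)
\]
induce equivalences between the full subcategories spanned by the objects $\xi\cY$, for $\cY\in\HH(Z)$.
\end{corollary}
\begin{proof}
The functors commute with $\xi$, so we only have to compare the spaces $\Map(\xi\cY',\xi\cY)$. These take colimits in $\cY'$ to limits. We may thus assume that $\cY'$ is a smooth $Z$-scheme which lifts to a smooth formal scheme $\fY$ over $\fX$. The deformation space and the completed normal bundle of $\fY$ are smooth over $\fD$ and $\fN$. By Lemma~\ref{lem:xi}, the three mapping spaces are those compared by Theorem~\ref{thm:purity} for $\fY$.
\end{proof}

\begin{corollary}
Let $\fo$ be a complete discrete valuation ring with residue field $k$ and fraction field $K$ of characteristic zero. Let $X$ and $Y$ be smooth and proper over $\fo$. If $X_K$ and $Y_K$ are $\AA^1$-equivalent, then the analytifications of $X_k\otimes k(\!(t)\!)$ and $Y_k\otimes k(\!(t)\!)$ are equivalent in the annular setting.
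\end{corollary}
\begin{proof}
By properness, the analytification $\rho^*X_K$ is the generic fibre of the completion of $X$, and likewise for $Y$. Lemmas~\ref{lem:xi} and~\ref{lem:rho} give $\xi X_k\simeq\xi Y_k$ over $\fo$. Now apply Corollary~\ref{cor:categories}.
\end{proof}

Theorem~\ref{thm:truncation} also applies to sheaves which do not come from the special fibre.

\begin{corollary}\label{cor:untilt}
To every motivic presheaf $F^\flat$ on adic $k$-algebras one can attach, functorially, a motivic presheaf $F^\sharp$ on $\cA_\Lambda$ with the following property. Let $P$ be the $t$-adic completion of a smooth $W$-algebra, where $t$ is a non-zero-divisor modulo $p$, and let $g\in P$. Then
\[
F^\sharp\bigl(P/(p-t^5g)\bigr)\simeq F^\flat(P/p).
\]
\end{corollary}
\begin{proof}
For $B\in\cD_3$ and an adic $k$-algebra $A$, let $\Tube(B)(A)$ be the set of pairs $(t_A,\varphi)$ of the following kind. The element $t_A\in A$ generates an ideal of definition, and $\varphi\colon B\to A/t_A^3$ is a homomorphism with $t\mapsto t_A$ and $a\mapsto0$. The functor $\Tube$ preserves fibre products and coverings, and $\Tube(B[x])\to\Tube(B)$ is a homotopy equivalence. So $F(B)=F^\flat(\Tube(B))$ is motivic. Put $F^\sharp=F^\an$.

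The algebra $P/(p-t^5g)$ is presented, with $a=t^3g$. By Theorem~\ref{thm:truncation}, the left side of the formula is $F^\flat(\Tube(P/(p,t^3)))$. Consider the presheaf of pairs $(t_A,\psi)$, where $\psi\colon P/p\to A$ is adic and $t_A\in\psi(t)+\psi(t)^3A$. It is isomorphic to $h_{P/p}\times\cO$. Its map to $\Tube(P/(p,t^3))$ is a trivial Kan fibration on singular constructions. Indeed, as in Lemma~\ref{lem:xi}, smoothness provides lifts along the surjection from $A\langle\Delta^n\rangle$ to the fibre product of $A\langle\partial\Delta^n\rangle$ and $A\langle\Delta^n\rangle/t_A^3$.
\end{proof}

\section{The sphere spectrum over Dedekind schemes}\label{sec:stable}

\noindent
Let $S$ be a Dedekind scheme of generic characteristic zero whose closed points have perfect residue fields of positive characteristic. We use the six operations on $\SH$ \cite{Ayo07,CD19}. A regular closed immersion $i\colon Z\to X$ with normal bundle $N$ has a purity map $\Sigma^{-N}\one_Z\to i^!\one_X$. These maps are compatible with composition and with transversal base change, and they are equivalences for smooth pairs \cite{DJK}.

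\begin{theorem}\label{thm:absolute}
The purity map is an equivalence for every closed immersion of regular schemes of finite type over $S$.
\end{theorem}

\subsection*{From analytic to algebraic tubes}
For an adic algebra $A$, let $i\colon A_\sigma\to\Spec A$ be the closed immersion and let $j$ be its open complement. Let $T=(\PP^1,\infty)$. For $m\geq0$ put
\[
\Psi_m(A)=\Map_{\SH(A_\sigma)}(\one,i^*j_*T^{\wedge m}).
\]
The formation of $i^*j_*$ commutes with base change along regular homomorphisms, by smooth base change, continuity and Popescu's theorem \cite[Tag 07GC]{Stacks}. By excellence, this applies to $A\to\hat B$ for every smooth $A$-algebra $B$. It follows that $\Psi_m$ is $\cO$-invariant and satisfies Nisnevich descent. A standard covering consists of the completed charts of a blow-up with centre in $A_\sigma$, so proper base change gives descent for it as well. Thus $\Psi_m$ is a motivic presheaf on $\cA$.

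\begin{proposition}\label{prop:psi}
Each $\Psi_m$ is pure.
\end{proposition}
\begin{proof}
Write $T$ also for $\rho^*T$. A $T$-spectrum $G$ of pointed presheaves on $\cA$ is \emph{local} if each $G_m$ is motivic and $G_m\simeq\Omega_TG_{m+1}$. For example, $\Psi$ is local. Since $T$ is motivically a suspension, the terms of a local spectrum are annular by Lemma~\ref{lem:annuli}(1). Hence the localization $\mathbf S$ of the suspension spectrum $(T^{\wedge m})_m$ is given by
\[
\mathbf S_m=\colim_l\Omega_T^lL(T^{\wedge(m+l)}),
\]
with $L$ the annular localization; cf.\ \cite[Thm.~4.12]{Hov01}. By Lemma~\ref{lem:xi} and Proposition~\ref{prop:pure} for $Z=\Spec k$, each $L(T^{\wedge(m+l)})$ is pure. Purity is preserved by filtered colimits. It is preserved by $\Omega_T$ because $A\langle x\rangle$ and $A\langle x^{\pm1}\rangle$ are regular families whenever $A$ is. So each $\mathbf S_m$ is pure. It now suffices to show that $\Psi_m(A)$ is a retract of $\mathbf S_m(A)$, compatibly with homomorphisms of adic algebras.

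Let $\mathbf E_m(A)=\Map_{\SH(A[1/\varpi])}(\one,T^{\wedge m})$. On the big site of schemes, the presheaves $\Map_{\SH(-)}(\one,T^{\wedge m})$ form the stable motivic localization of the suspension spectrum, as one checks on each smooth site. The functor $\rho^*$ preserves colimits, smash products and, by Lemma~\ref{lem:rho}, motivic equivalences. So it preserves stable equivalences, and $\mathbf S$ is also the localization of $\mathbf E$. The canonical map $\mathbf E\to\Psi$ therefore factors as $\mathbf E\to\mathbf S\to\Psi$.

Fix $A$. A local spectrum $G$ defines an object $G_A\in\SH(A)$ by $B\mapsto G(\hat B)$ on smooth $A$-algebras. We have $j^*G_A=0$, because $\hat B=0$ if $\varpi$ is invertible in $B$. By the base change property above, $\Psi_A=i_*i^*j_*\one$. Pullback along $B[1/\varpi]\to\hat B[1/\varpi]$, followed by $\mathbf E\to\mathbf S\to\Psi$, gives maps
\[
j_*\one\longrightarrow\mathbf S_A\longrightarrow\Psi_A=i_*i^*j_*\one
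\]
whose composite is the unit of the adjunction. By the localization theorem, $\mathbf S_A$ lies in the image of $i_*$. So the first map factors uniquely through a map $\Psi_A\to\mathbf S_A$. By uniqueness, this is a section of the second map and is compatible with change of $A$. Evaluating on $A$ gives the required retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absolute}]
The assertion is local, so let $X$ be affine. Suppose first that $Z$ is smooth over the residue field $k$ of a closed point of $S$. Let $\fX$ be the completion of $X$ along $Z$. It is a formal scheme over $W(k)$, and $\fD$ is the completion of the algebraic deformation space $D$. Blowing up $Z$ and using proper and regular base change, we find
\[
\Psi_m(\fX_\eta)=\Map(\one_Z,i^*j_*T^{\wedge m}),
\]
and similarly for the pairs $(D,Z\times\AA^1)$ and $(N,Z)$. By Proposition~\ref{prop:psi} and Lemma~\ref{lem:global}, restriction identifies these three spaces. It also identifies the three spaces $\Map(\one,i^*T^{\wedge m})$, by $\AA^1$-invariance. By the fibre sequence $i^!\to i^*\to i^*j_*j^*$, it identifies the three spaces $\Map(\one,i^!T^{\wedge m})$.

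The purity maps are compatible with these restrictions, and the one for $(N,Z)$ is an equivalence. So the purity map for $(X,Z)$ induces an equivalence on $\Map(\one_Z,T^{\wedge m}\wedge-)$ for all $m\geq 0$. The same holds after any smooth base change of $X$. Since smooth $Z$-schemes lift locally to smooth $X$-schemes, the purity map is an equivalence.

In general, let $M$ be the cone of the purity map. Over a dense open subset of $S$ both $X$ and $Z$ are smooth, so $M$ is supported on finitely many closed fibres of $Z$. Stratify these fibres by locally closed subschemes $\iota\colon Y\to Z$ which are smooth over the residue fields. The first case applies to $Y\subset Z$ and to $Y\subset X$. By compatibility with composition, $\iota^!M=0$ for all strata. Hence $M=0$.
\end{proof}

\subsection*{Connectivity without a shift}

\begin{corollary}
Suppose in addition that the residue fields of $S$ are infinite. Then the Nisnevich homotopy sheaves $\pi_n(\GG_m^{\wedge q})$ of the sphere spectrum in $\SH(S)$ vanish for all $n<0$ and all $q\in\mathbb{Z}$.
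\end{corollary}
\begin{proof}
At points of the generic fibre this is Morel's theorem \cite{Mor05}. Consider a point in a closed fibre of a smooth $S$-scheme, and let $O$ be the local ring at the generic point of its component in that fibre. By \cite[Thm.~2.1, Cor.~4.7 and the proof of Prop.~4.5]{SS}, a section of a homotopy presheaf which vanishes on $O$ has zero germ at the given point. So it suffices to prove the vanishing over $O$.

The ring $O$ is a discrete valuation ring. Let $\pi$ be a uniformizer, $K$ the fraction field and $\kappa$ the residue field. By Theorem~\ref{thm:absolute} and continuity, $i^!\GG_m^{\wedge q}\simeq\GG_m^{\wedge(q-1)}[-1]$. Use the localization sequence together with Morel's results over $K$ and $\kappa$ \cite{Mor05,Mor12}. They show that the homotopy groups over $O$ vanish for $n\leq-2$, and that the group for $n=-1$ is the cokernel of a boundary map
\[
\partial\colon K^{\mathrm{MW}}_q(K)\longrightarrow K^{\mathrm{MW}}_{q-1}(\kappa).
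\]
The element $\partial[\pi]$ is a unit, by transversal base change from the zero section of $\AA^1$. The image of $\partial$ is stable under multiplication by $\eta$ and by symbols of units of $O$. Their images generate the ring $K^{\mathrm{MW}}_*(\kappa)$, so $\partial$ is surjective.
\end{proof}

\begin{thebibliography}{DHKY21}

\bibitem[AHW17]{AHW} A.~Asok, M.~Hoyois, M.~Wendt, \emph{Affine representability results in $\AA^1$-homotopy theory, I: Vector bundles}, Duke Math. J. \textbf{166} (2017).

\bibitem[Ayo06]{Ayo06} J.~Ayoub, \emph{Un contre-exemple \`a la conjecture de $\AA^1$-connexit\'e de F.~Morel}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006).

\bibitem[Ayo07]{Ayo07} J.~Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique}, Ast\'erisque \textbf{314}, \textbf{315} (2007).

\bibitem[Ayo15]{Ayo15} J.~Ayoub, \emph{Motifs des vari\'et\'es analytiques rigides}, M\'em. Soc. Math. Fr. \textbf{140--141} (2015).

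\bibitem[AGV22]{AGV} J.~Ayoub, M.~Gallauer, A.~Vezzani, \emph{The six-functor formalism for rigid analytic motives}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem[BGV23]{BGV} F.~Binda, M.~Gallauer, A.~Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.

\bibitem[BK25]{BK} T.~Bouis, A.~Kundu, \emph{$\AA^1$-connectivity of motivic spaces}, arXiv:2512.10712.

\bibitem[\v{C}S24]{CS24} K.~\v{C}esnavi\v{c}ius, P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math. \textbf{199} (2024).

\bibitem[CD19]{CD19} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[D\'eg18]{Deg18} F.~D\'eglise, \emph{Orientation theory in arithmetic geometry}, in: $K$-Theory (Mumbai, 2016), Hindustan Book Agency, 2018.

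\bibitem[DFJK21]{DFJK} F.~D\'eglise, J.~Fasel, F.~Jin, A.~A.~Khan, \emph{On the rational motivic homotopy category}, J. \'Ec. polytech. Math. \textbf{8} (2021).

\bibitem[DJK21]{DJK} F.~D\'eglise, F.~Jin, A.~A.~Khan, \emph{Fundamental classes in motivic homotopy theory}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[Del84]{Del84} P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[DHKY21]{DHKY} N.~Deshmukh, A.~Hogadi, G.~Kulkarni, S.~Yadav, \emph{Gabber's presentation lemma over noetherian domains}, J. Algebra \textbf{569} (2021).

\bibitem[Dru19]{Dru} A.~Druzhinin, \emph{Stable connectivity over a base}, arXiv:1911.05014.

\bibitem[Fuj02]{Fuj02} K.~Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}, Adv. Stud. Pure Math. \textbf{36} (2002).

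\bibitem[GR03]{GR03} O.~Gabber, L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer, 2003.

\bibitem[Hov01]{Hov01} M.~Hovey, \emph{Spectra and symmetric spectra in general model categories}, J. Pure Appl. Algebra \textbf{165} (2001).

\bibitem[KS21]{KS21} K.~Kurano, K.~Shimomoto, \emph{Ideal-adic completion of quasi-excellent rings (after Gabber)}, Kyoto J. Math. \textbf{61} (2021).

\bibitem[Mor05]{Mor05} F.~Morel, \emph{The stable $\AA^1$-connectivity theorems}, $K$-Theory \textbf{35} (2005).

\bibitem[Mor12]{Mor12} F.~Morel, \emph{$\AA^1$-algebraic topology over a field}, Lecture Notes in Math. \textbf{2052}, Springer, 2012.

\bibitem[MV99]{MV99} F.~Morel, V.~Voevodsky, \emph{$\AA^1$-homotopy theory of schemes}, Publ. Math. IH\'ES \textbf{90} (1999).

\bibitem[Par24]{Park} D.~Park, \emph{Log motivic nearby cycles}, arXiv:2405.14083.

\bibitem[R\"on26]{Ron} O.~R\"ondigs, \emph{The zeroth stable homotopy groups of motivic spheres over the integers}, arXiv:2610.03069.

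\bibitem[SS16]{SS} J.~Schmidt, F.~Strunk, \emph{Stable $\AA^1$-connectivity over Dedekind schemes}, arXiv:1602.08356.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 2, Lecture Notes in Math. \textbf{270}, Springer, 1972.

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Vez19]{Vez19} A.~Vezzani, \emph{A motivic version of the theorem of Fontaine and Wintenberger}, Compos. Math. \textbf{155} (2019).

\end{thebibliography}

\end{document}
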